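\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\p}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ti}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

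\title[Blow-up for fifth order mKdV type equations]
{Finite time blow-up for fifth order modified KdV type equations with periodic boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{fifth order modified KdV, blow-up, self-similar solution, breather, Cauchy problem}

\begin{document}

\begin{abstract}
We prove that smooth solutions of fifth order modified KdV type equations on the torus can blow up in finite time.
For all coefficients near those of the focusing integrable equation, there is a solution whose mass and energy both become infinite in finite time if and only if neither of them is a conserved quantity.
In that case the initial data which blow up on the line are dense in $H^s(\R)$.
The singularity is self-similar, and its profile is obtained by gluing four travelling breathers.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with real-valued solutions of the fifth order modified KdV type equations
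\begin{align}
&\p_t u+\p_x^5u+N(u)=0,\label{eq}\\
&N(u):=\al(\p_xu)^3+\be\p_x(u(\p_xu)^2)+\ga\p_x(u\p_x^2(u^2))+6\de\p_x(u^5),\notag
\end{align}
where $c:=(\al,\be,\ga,\de)\in\R^4$ and $x\in\T=\R/2\pi\Z$. The case $x\in\R$ will be treated at the same time.

The local theory of \eqref{eq} is well developed.
On the line, Kwon \cite{Kwo2} obtained local well-posedness in $H^s$ for $s\ge3/4$.
On the torus, the integrable case $c=(0,0,\ga,\ga^2/25)$ was solved by Kwak \cite{Kwa} for $s>2$ and by Kwak and Lee \cite{KL} for $s\ge2$.
Tsugawa \cite{T} proved local well-posedness for every $c$ and all integers $s\ge13$.
Kato and Tsugawa \cite{KT} proved unconditional local well-posedness for $s\ge3/2$, provided that $\al=\be$ or $\ga=0$.

Much less is known about the lifespan.
The $H^2$ solutions of \cite{KT} are global in the Hamiltonian case $\al=\be=0$, and one would like to know whether such a restriction is really needed.
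The scaling critical Sobolev exponent is $-1/2$, so even $L^2$ is subcritical.
To our knowledge, no smooth solution of \eqref{eq} was known to become singular, for any $c$.
We show that singularities do occur, and that they occur for almost all coefficients near the focusing integrable ones.

Following \cite{KT}, we set $\sigma:=(\be+3\ga)/30$ and
\begin{align*}
&E_1(f):=\int f^2\,dx,\qquad E_2(f):=\int\frac12(\p_xf)^2-\sigma f^4\,dx,\\
&A_1:\ \al=\be,\qquad A_2:\ (\al-3\be+6\ga)(\be+3\ga)=450\de .
\end{align*}
Under $A_1$ the mass $E_1$ is conserved, and under $A_2$ the energy $E_2$ is conserved. The main theorem says that near the focusing integrable equation these are the only obstructions to their simultaneous blow-up.

\begin{thm}\label{thm1}
There is an open set $\mathcal U\subset\R^4$ containing $(0,0,\ga,\ga^2/25)$ for all $\ga>0$ such that the following are equivalent for $c\in\mathcal U$.

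\noindent{\upshape(i)} Neither $A_1$ nor $A_2$ holds.

\noindent{\upshape(ii)} There are $T\in(0,\infty)$ and a solution $u\in C^\infty([0,T)\times\T)$ of \eqref{eq} such that $E_1(u(t))\to\infty$ and $E_2(u(t))\to\infty$ as $t\uparrow T$.
\end{thm}

\begin{rem}
For example, blow-up occurs for $c=(\al,0,5,1)$ and for $c=(0,\be,5,1)$ whenever $\al$ or $\be$ is small and nonzero. Thus global existence for the integrable equation is destroyed by arbitrarily small perturbations, even by perturbations in divergence form.
The coefficients in (i) satisfy $\al\ne\be$ and $\ga\ne0$, which is the case not covered by \cite{KT}.
We do not claim that all solutions are global when $A_1$ or $A_2$ holds. The defocusing case and the stability of the blow-up are also left open.
\end{rem}

The singularity can be described precisely. It is convenient to put the blow-up time at $t=0$ and to write
\[
\la=\la(t):=(5|t|)^{-1/5}\qquad(t<0).
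\]
The function $\la F(\la x)$ solves \eqref{eq} if and only if
\begin{equation}\label{prof}
F^{(5)}+N(F)+(zF)'=0 .
\end{equation}
A \emph{profile} is a real solution of \eqref{prof} on $\R$ such that
\begin{equation}\label{decay}
|F^{(j)}(z)|\le C_j(1+|z|)^{-1-j}\qquad(j\ge0).
\end{equation}

\begin{thm}\label{thm2}
Let $c\in\mathcal U$ satisfy neither $A_1$ nor $A_2$. Then there are infinitely many profiles $F$ with $E_2(F)>0$.
Let $F$ be one of them, let $\M$ be $\T$ or $\R$, and let $x_1,\dots,x_l\in\M$ be distinct. Let $\chi$ be a smooth function with sufficiently small support which equals $1$ near $0$.
Then there are $T>0$ and a solution $u\in C([-T,0):H^\infty(\M))$ of \eqref{eq} such that
\[
u(t,x)-\sum_{j=1}^l\chi(x-x_j)\,\la F(\la(x-x_j))
\]
is bounded in every $H^m(\M)$, and
\begin{equation}\label{rates}
E_1(u(t))=l\la E_1(F)+O(1),\qquad E_2(u(t))=l\la^3E_2(F)+O(1).
\end{equation}
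\end{thm}

\begin{cor}\label{cor}
Let $c$ be as in Theorem \ref{thm2} and $s\ge0$. The set of $\vp\in H^\infty(\R)$ for which the solution of \eqref{eq} with $u(0)=\vp$ blows up at a finite positive time is dense in $H^s(\R)$. In particular, arbitrarily small data blow up.
\end{cor}

For the generalized KdV equation, blow-up was proved by Martel and Merle \cite{MM} in the $L^2$ critical case. In the slightly supercritical case, Koch \cite{Ko} constructed self-similar profiles by bifurcation from the soliton and Lan \cite{La} obtained stable self-similar blow-up.
Self-similar solutions of subcritical equations such as the modified KdV equation were studied in \cite{BW} and \cite{CCV}. They have slowly decaying oscillating tails, which \eqref{decay} excludes.
Yang \cite{Y} found by formal asymptotics that non-Hamiltonian perturbations of the fifth order KdV equation can change the long time behavior of its solitons.

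The main task in our proof is to find a profile. Multiplying \eqref{prof} by $F$ gives $\frac12E_1(F)=(\be-\al)\int F(F')^3$, so a nonzero profile is not even about any point.
For large positive $z$, \eqref{prof} is a slow perturbation of the equation for waves travelling to the left.
In the integrable case the latter has a circle of explicit solutions, because certain breathers of the modified KdV equation are travelling waves of \eqref{eq}.
For nearby $c$ we find many even waves, each made of two breathers.
When such a wave is made slightly asymmetric, it gains or loses $E_1$ and $E_2$, at rates recorded by one complex number $v$.
Self-similar scaling prescribes both rates. We show that they can be attained by combining two even waves whose numbers $v$ are linearly independent over $\R$ (Section 4).
Such a pair exists because of the singularities of the breather in the complex domain (Section 5).
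Once a profile is known, we solve \eqref{eq} backward from the singular time (Sections 6 and 7). No spectral information on the profile is needed.

Several tools have a long history. Multi-pulse orbits near a saddle-focus go back to Devaney \cite{D}; see \cite{Li} and \cite{H} for gluing methods and reversible systems, and \cite{RK} for multi-bump self-similar solutions of the Schr\"odinger equation.
The backward construction is due to Merle \cite{Me}; see \cite{CMZ} for its use with approximate solutions of high order. The corrected energy of Section 6 is a rescaled version of those of Kwon \cite{Kwo1} and Tsugawa \cite{T}.

We end the introduction with some notation. Integrals are taken with respect to the Lebesgue measure, and $H^\infty:=\bigcap_mH^m$. We write $a\sim b$ if $a/b$ lies between two positive constants. The differential of a polynomial $P$ on $\R^5$ is $dP$, and $e_0,\dots,e_4$ is the standard basis of $\R^5$.

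\section{notation and preliminary lemmas}

In this section we rewrite \eqref{prof} as a first order system and collect its algebraic properties. Put
\[
p:=\al-\be,\qquad q:=60\de-4\sigma(\al-3\be+6\ga).
\]
Then $A_1$ means $p=0$ and $A_2$ means $q=0$. We have
\[
N(f)=2\ga f^2f'''+(2\be+8\ga)ff'f''+(\al+\be+2\ga)(f')^3+30\de f^4f'.
\]
For $X=(X_0,\dots,X_4)\in\R^5$, let $N(X)$ be this polynomial with $X_j$ in place of $f^{(j)}$. Define
\begin{align*}
&\cA X:=(X_1,X_2,X_3,X_4,-4X_1),\qquad G(X):=-N(X)e_4,\\
&DX:=-\tfrac15(X_0,\,2X_1,\,3X_2,\,4X_3,\,5X_4+16X_0),
\end{align*}
and consider
\begin{equation}\label{sys}
\dot X=\cA X+G(X)+b(y)DX .
\end{equation}
When $b=0$, this is the equation for the jet $(f,f',\dots,f^{(4)})$ of a travelling wave $u=f(x+4t)$. We call it the \emph{autonomous system}.
For $z>0$, put
\begin{equation}\label{scaled}
h:=(z/4)^{1/4},\qquad \tau:=\tfrac45zh,\qquad X_j(\tau):=h^{-j-1}F^{(j)}(z).
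\end{equation}
Then $d\tau=h\,dz$, $h'/h^2=1/(5\tau)$ and $h^5=5\tau/16$. Hence \eqref{prof} on $z>0$ is exactly \eqref{sys} with $y=\tau$ and $b=1/\tau$. We call $X$ the \emph{scaled jet} of $F$.

Let $\mu:=1+i$. For $\xi,\eta\in\C$ and $k\in\R$, we write $X=[\xi,\eta,k]$ if
\[
X_j=\Re\big(\mu^j\xi+(-\mu)^j\eta\big)+k\de_{j0}\qquad(0\le j\le4),
\]
where $\de_{j0}$ is the Kronecker symbol. We use the norm $|X|:=|\xi|+|\eta|+|k|$. Since $\mu^4=-4$,
\[
e^{y\cA}[\xi,\eta,k]=[e^{\mu y}\xi,e^{-\mu y}\eta,k].
\]
By Gronwall's inequality, the propagator of $\dot W=(\cA+\Gamma(y))W$ from $s$ to $y$ has norm at most
\begin{equation}\label{gron}
\exp\Big(|y-s|+\Big|\int_s^y|\Gamma|\Big|\Big).
\end{equation}
The reflection $\cR X:=(X_0,-X_1,X_2,-X_3,X_4)$ exchanges $\xi$ and $\eta$ and preserves $k$. If $X(y)$ solves \eqref{sys}, then $\cR X(-y)$ solves it with $-b(-y)$ in place of $b(y)$.

\begin{lem}\label{lem_flux}
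{\upshape(i)} Smooth solutions of \eqref{eq} on $\T$ satisfy
\[
\frac{d}{dt}E_1(u)=-2p\int u(\p_xu)^3,\qquad \frac d{dt}E_2(u)=-q\int u^3(\p_xu)^3 .
\]
{\upshape(ii)} There are polynomials $\kappa:\R^5\to\R$ and $J:\R^5\to\C$, depending continuously on $c$, such that $J\circ\cR=J$,
\[
\kappa(X)=4k+O(|X|^3),\qquad J(X)=\xi\eta-\tfrac14k^2+O(|X|^4),
\]
and solutions of the autonomous system satisfy
\[
\frac d{dy}\kappa(X)=-\al X_1^3,\qquad \frac d{dy}J(X)=\fm(X):=\frac p8X_0X_1^3+\frac{iq}{16}X_0^3X_1^3 .
\]
{\upshape(iii)} If $p=q=0$ and $X$ is an exponentially decaying solution of the autonomous system on $\R$, then
\[
\int_\R dJ(X)DX\,dy=\tfrac15\big(E_1(X_0)+3iE_2(X_0)\big).
\]
\end{lem}

\begin{proof}
Modulo derivatives of differential polynomials in $f$, we have $(f')^3f''\equiv0$ and
\begin{align*}
&f^3f'''\equiv3f(f')^3,&&f^2f'f''\equiv-f(f')^3,\\
&f^2f''f'''\equiv-ff'(f'')^2,&&f^3f^{(5)}\equiv-15ff'(f'')^2,\\
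&f^4f'f''\equiv-2f^3(f')^3,&&f^5f'''\equiv10f^3(f')^3.
\end{align*}
Therefore
\begin{align*}
f\,(f^{(5)}+N(f))&=P_1'+pf(f')^3,\\
-(f''+4\sigma f^3)(f^{(5)}+N(f))&=P_2'+qf^3(f')^3,
\end{align*}
which proves (i). Here $P_1,P_2$ are even polynomials in the jet of $f$. They are homogeneous of weights $6$ and $8$ when $X_j$ has weight $j+1$, and so they are invariant under $\cR$. Their quadratic parts are $X_0X_4-X_1X_3+\frac12X_2^2$ and $-X_2X_4+\frac12X_3^2$. Put
\[
I_1:=P_1+2X_0^2,\qquad I_2:=P_2-2X_1^2-4\sigma X_0^4,\qquad J:=-\tfrac18I_1-\tfrac i{16}I_2 .
\]
The quadratic parts of $I_1$ and $I_2$ are $-8\Re(\xi\eta)+2k^2$ and $-16\Im(\xi\eta)$. Let $\kappa$ be the polynomial $f^{(4)}+4f+\be f(f')^2+\ga f(f^2)''+6\de f^5$. Since $X_4+4X_0=4k$, we obtain (ii).

We have $\p_{X_4}I_1=X_0$ and $\p_{X_4}I_2=-X_2-4\sigma X_0^3$. Thus Euler's identity for $P_1$ and $P_2$ gives
\begin{align*}
5\,dI_1(X)DX&=-6I_1-8X_0^2,\\
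5\,dI_2(X)DX&=-8I_2-8X_1^2+16X_0X_2+48\sigma X_0^4 .
\end{align*}
In (iii), $I_1$ and $I_2$ vanish along $X$, and integration gives the formula.
\end{proof}

For $\zeta\in\C$, let $\Phi_\zeta$ be the maximal solution of the autonomous system which is $O(e^y)$ at $-\infty$ and satisfies
\begin{equation}\label{unst}
\Phi_\zeta(y)=[\zeta e^{\mu y},0,0]+\int_{-\infty}^ye^{(y-s)\cA}G(\Phi_\zeta(s))\,ds .
\end{equation}
By the contraction principle, $\Phi_\zeta$ is unique, it is real analytic in $(\zeta,c)$, and it equals $[\zeta e^{\mu y},0,0]+O(e^{3y})$ at $-\infty$. Moreover, $\Phi_\zeta(\cdot+s)=\Phi_{\zeta e^{\mu s}}$.
If $\Phi_\zeta$ exists on $(-\infty,0]$, let $H(\zeta)\in\C$ be the value of $\xi-\eta$ at $\Phi_\zeta(0)$.

\begin{defn}
We call $\Phi=\Phi_\zeta$ an \emph{even wave} if $\zeta\ne0$ and $H(\zeta)=0$. It then exists on $\R$ and $\Phi(-y)=\cR\Phi(y)$. It is \emph{regular} if $\zeta$ is an isolated zero of $H$ with nonzero index. We write $E_2(\Phi)$ for the energy of its first component.
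\end{defn}

For an even wave $\Phi$ and $\nu\in\R$, consider
\begin{equation}\label{lin}
\dot W=(\cA+G'(\Phi))W+\nu D\Phi .
\end{equation}
A solution is called \emph{odd} if $\cR W(0)=-W(0)$. Then $W(-y)=-\cR W(y)$ for all $y$. By \eqref{gron}, $|W|\le Ce^{|y|}$, so that $\dot W=\cA W+O(e^{-|y|})$. Hence the $\xi$ component $\xi_W$ of $W$ has a limit
\[
B(W):=\lim_{y\to+\infty}e^{-\mu y}\xi_W(y).
\]

\begin{lem}\label{lem_B}
If $\Phi=\Phi_\zeta$ is an even wave and $W$ is an odd solution of \eqref{lin}, then
\[
\zeta B(W)=\int_{-\infty}^0\big\{d\fm(\Phi)W+\nu\,dJ(\Phi)D\Phi\big\}\,dy .
\]
\end{lem}

\begin{proof}
We have $\fm(X)=dJ(X)(\cA X+G(X))$, so the integrand is the derivative of $dJ(\Phi)W$. It is an even function of $y$, because $J\circ\cR=J$ and $\fm\circ\cR=-\fm$. The function $dJ(\Phi)W$ vanishes at $y=0$. It tends to $\zeta B(W)$ at $+\infty$, where $\Phi=[0,\zeta e^{-\mu y},0]+O(e^{-3y})$.
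\end{proof}

\begin{defn}\label{def_adm}
For $j=1,2$, let $\Phi_j=\Phi_{\zeta_j}$ be a regular even wave. Let $Z_j$ and $Y_j$ be odd solutions of \eqref{lin} with $\nu=0$ and $\nu=1$, respectively, and put
\[
v_j:=\zeta_jB(Z_j),\qquad g_j:=\zeta_jB(Y_j).
\]
The pair $(\Phi_1,\Phi_2)$ is \emph{admissible} if these solutions can be chosen so that $v_1,v_2$ are linearly independent over $\R$ and $g_j\notin\R v_j$ for at least one $j$.
\end{defn}

\section{solutions near infinity}

The purpose of this section is to construct the two tails of a profile. The coefficients $c\in\R^4$ are fixed and arbitrary.

\begin{prop}\label{prop_far}
Let $K\ge1$, let $\tau_0$ be sufficiently large, and let $z_0$ correspond to $\tau_0$ by \eqref{scaled}. For $\om\in\C$ and $k\in\R$ with $|\om|,|k|\le K$, there are solutions $F^-$ on $(-\infty,z_0]$ and $F^+$ on $[z_0,\infty)$ of \eqref{prof} which satisfy \eqref{decay}. The values $X^\pm(\tau_0)$ of their scaled jets are continuous in $(\tau_0,\om,k)$. As $\tau_0\to\infty$, uniformly in $\om$ and $k$,
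\begin{align*}
&\tau_0^{1/2}X^-(\tau_0)=[\om,0,0]+o(1),\qquad \tau_0^{1/2}X^+(\tau_0)=[0,\om,k]+o(1),\\
&\int_{-\infty}^{z_0}(F^-)^4\,dz+\int_{z_0}^\infty(F^+)^4\,dz=O(1).
\end{align*}
\end{prop}

We need one lemma for the proof. To treat both ends together, consider
\begin{equation}\label{profi}
F^{(5)}+N(F)+\iota(zF)'=0\qquad(z>0,\ \iota=\pm1).
\end{equation}
The case $\iota=-1$ is \eqref{prof} on $z<0$ after reflection. By \eqref{scaled}, it becomes $\dot X=\cA_\iota X+G(X)+\tau^{-1}D_\iota X$, where $D_\iota$ is a constant matrix and the eigenvalues of $\cA_\iota$ are the five simple roots of $x^5+4\iota x$. Let $\Pi$ be the spectral projection for the eigenvalues with negative real part. Its rank is $2$ for $\iota=1$ and $1$ for $\iota=-1$. For $s\ge0$, we have $|e^{s\cA_\iota}\Pi|\le Ce^{-s}$ and $|e^{-s\cA_\iota}(1-\Pi)|\le C$.

\begin{lem}\label{lem_far}
Let $K\ge1$ and let $\tau_0$ be sufficiently large. For $|a|\le K\tau_0^{1/2}$ and $\Omega\in\Pi\R^5$ with $|\Omega|\le K\tau_0^{-1/2}$, there is a solution of \eqref{profi} on $\tau\ge\tau_0$ which satisfies \eqref{decay} and
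\[
|X(\tau)|\le C\frac{\tau_0^{1/2}}{\tau},\qquad X(\tau_0)=\frac{4a}{5\tau_0}e_0+\Omega+O(\tau_0^{-3/2}).
\]
The value $X(\tau_0)$ is continuous in $(\tau_0,a,\Omega)$. If $N$ is replaced by $0$, then $X(\tau_0)$ is linear and injective in $(a,\Omega)$. For fixed $\tau_0$, the values for $N$ and for $0$ differ by $O((|a|+|\Omega|)^3)$.
\end{lem}

\begin{proof}
Equation \eqref{profi} has a formal solution $\sum_{n\ge0}a_nz^{-1-5n}$ with $a_0=a$. Indeed, $5\iota na_n$ is determined by $a_0,\dots,a_{n-1}$. By induction, $a_n$ is an odd polynomial in $a$ of degree at most $4n+1$. Let $F_M$ be the sum over $n\le M$ and let $X^M$ be its scaled jet. For $\tau\ge\tau_0$ we have $(1+|a|)^4z^{-5}\le C\tau^{-2}$. Hence
\[
X^M=\frac{4a}{5\tau}\big(e_0+O(\tau^{-1})\big),
\]
and $X^M$ solves the system up to an error $r_M=O(|a|\tau^{-2M-4})$.

We look for $X=X^M+W$. Then $\dot W=\cA_\iota W+R(\tau,W)$, where
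\[
R=G(X^M+W)-G(X^M)+\tau^{-1}D_\iota W-r_M.
\]
Put $W_0:=e^{(\tau-\tau_0)\cA_\iota}\Omega$ and consider
\begin{equation}\label{perron}
W(\tau)=W_0(\tau)+\int_{\tau_0}^\tau e^{(\tau-s)\cA_\iota}\Pi R\,ds-\int_\tau^\infty e^{(\tau-s)\cA_\iota}(1-\Pi)R\,ds
\end{equation}
in the ball $\|W-W_0\|\le1$, where $\|W\|:=\sup_{\tau\ge\tau_0}\tau_0^{1/2}(\tau/\tau_0)^M|W(\tau)|$.
Let $\tau_0$ be large in terms of $M$. In this ball $|X^M|+|W|\le C_K\tau^{-1/2}$, so $R$ has Lipschitz constant $C_K/\tau$ with $C_K$ independent of $M$. The right-hand side of \eqref{perron} therefore has Lipschitz constant $C_K(\tau_0^{-1}+M^{-1})$. We fix $M\ge2$ so that this is at most $1/2$. Since
\[
|R(\tau,W_0)|\le C\tau_0^{-3/2}e^{-(\tau-\tau_0)}+C\tau^{-2M-3},
\]
there is a fixed point, and it satisfies $\|W-W_0\|\le C/\tau_0$. This gives the two estimates. Continuity follows from the uniform convergence of the Picard iterates, written in the variable $\tau-\tau_0$.

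For $N=0$ the construction is linear. It is injective because $a=\lim zF$, and $\Omega=\Pi X(\tau_0)$ if $a=0$. For fixed $\tau_0$ we have $\|W\|\le C(|a|+|\Omega|)$. All contributions of $N$ to $X^M$ and $R$ are at least cubic, which proves the last assertion.

It remains to prove \eqref{decay}. Let $M'>M$. The difference $\ti W:=X-X^{M'}$ is $O(\tau^{-M})$ and solves
\[
\frac{d}{d\tau}\ti W=(\cA_\iota+\Gamma)\ti W+O(\tau^{-2M'}),\qquad|\Gamma|\le C_K/\tau,
\]
for large $\tau$. On a sufficiently distant half-line, the corresponding linear equation \eqref{perron} is a contraction for both weights $\tau^M$ and $\tau^{M'}$. Thus $\ti W=O(\tau^{-M'})$. Differentiating \eqref{profi}, we see that each further derivative of $F-F_{M'}$ costs at most a factor $z$. As $M'$ is arbitrary, \eqref{decay} follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_far}]
For $F^+$ we apply Lemma \ref{lem_far} with $\iota=1$, $a=\frac54k\tau_0^{1/2}$ and $\Omega=\tau_0^{-1/2}[0,\om,0]$. The integral bound follows from $F^4dz=h^3X_0^4d\tau$ and $h\sim\tau^{1/5}$.

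For $F^-$ we apply Lemma \ref{lem_far} with $\iota=-1$ and one fixed value of $\tau_0$, and continue the solutions over a compact interval of $z$ up to $\tau=1$. This gives a two-dimensional space $\mathcal S$ of solutions of
\begin{equation}\label{linprof}
\psi^{(5)}+(z\psi)'=0
\end{equation}
satisfying \eqref{decay} at $-\infty$. For small $\psi\in\mathcal S$, it also gives a solution $F_\psi$ of \eqref{prof} satisfying \eqref{decay} at $-\infty$. The scaled jet of $F_\psi$ at $\tau=1$ is continuous in $\psi$ and differs from that of $\psi$ by $O(|\psi|^3)$, where $|\cdot|$ is any norm on $\mathcal S$.

The eigenvalues $\Lambda$ of $\cA$ are simple. By Levinson's theorem \cite[Chapter 3, Theorem 8.1]{CL}, the system $\dot X=(\cA+\tau^{-1}D)X$ has a basis of solutions $\tau^{d_\Lambda}e^{\Lambda\tau}(V_\Lambda+o(1))$, where $d_\Lambda\in\C$ and $V_\Lambda$ is an eigenvector. Put $d:=d_\mu$ and $\rho(\tau):=|\tau^de^{\mu\tau}|$. Then the propagator from $s$ to $\tau\ge s\ge1$ is $O(\rho(\tau)/\rho(s))$. The scaled jet of each real solution $\psi$ of \eqref{linprof} equals
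\[
[\ell(\psi)\tau^de^{\mu\tau},0,0]+o(\rho(\tau)),\qquad\ell(\psi)\in\C .
\]
The kernel of $\ell$ has dimension three. It therefore coincides with the space given by Lemma \ref{lem_far} for $\iota=1$ and $N=0$. So if $\psi\in\mathcal S$ and $\ell(\psi)=0$, then $\psi$ satisfies \eqref{decay} on $\R$. Multiplying \eqref{linprof} by $\psi$ gives $\int\psi^2=0$. Hence $\ell:\mathcal S\to\C$ is an isomorphism.

We choose $\psi\in\mathcal S$ with $\ell(\psi)\tau_0^de^{\mu\tau_0}=\tau_0^{-1/2}\om$ and put $F^-:=F_\psi$. Then $\rho(\tau_0)|\psi|=O(\tau_0^{-1/2})$. By Duhamel's formula and a continuity argument, $F^-$ exists up to $\tau_0$, and on $[1,\tau_0]$ its scaled jet differs from that of $\psi$ by $O(\rho(\tau)^3|\psi|^3)$. This proves the remaining assertions.
\end{proof}

\section{the gluing argument}

The coefficients are still arbitrary. The result of this section is the following criterion.

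\begin{prop}\label{prop_glue}
Assume that there is an admissible pair $(\Phi_1,\Phi_2)$ with $E_2(\Phi_1)+E_2(\Phi_2)>0$. Then there are profiles $F_n$ with $E_2(F_n)\to\infty$.
\end{prop}

We first describe the passage of a solution of \eqref{sys} along one wave.

\begin{lem}\label{lem_pass}
Let $L=L_n\to\infty$, and let $b_n$ be continuous functions with $e^{2L}b_n\to\nu$ uniformly on $[-L,L]$. Let $X_n$ solve \eqref{sys} with $b=b_n$ and
\[
e^{L}X_n(-L)=[\zeta e^{-iL},0,k]+o(1).
\]
Assume that $\Phi=\Phi_\zeta$ exists on $(-\infty,0]$. Then the following hold for large $n$.

\noindent{\upshape(i)} $X_n$ exists on $[-L,0]$, $|X_n(y)|\le Ce^y$ there, and $X_n\to\Phi$ locally uniformly.

\noindent{\upshape(ii)} Assume moreover that $\Phi$ is an even wave and that
\[
\tfrac12e^{2L}\big(X_n(0)-\cR X_n(0)\big)\to W(0)
\]
for an odd solution $W$ of \eqref{lin}. Then $X_n$ exists on $[-L,L]$, $|X_n(y)|\le Ce^{-|y|}$ there, and
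\[
e^LX_n(L)=[2B(W)e^{iL},\zeta e^{-iL},k]+o(1).
\]
\end{lem}

\begin{proof}
(i) Put $\Delta(y):=e^{-y}|X_n(y)-\Phi(y)|$. As long as $\Delta\le|k|+1$, Duhamel's formula gives
\[
\Delta(y)\le|k|e^{-y-L}+o(1)+C\int_{-L}^ye^{2s}\Delta(s)\,ds ,
\]
since $\int|b_n|\to0$. By Gronwall's inequality, $\Delta(y)\le|k|e^{-y-L}+o(1)$, which closes the estimate.

(ii) For $0\le y\le L$, put $\ti X_n(y):=\cR X_n(-y)$ and $V_n:=\frac12e^{2L}(X_n-\ti X_n)$. By (i), $|\ti X_n|\le Ce^{-y}$. We have
\[
\dot V_n=(\cA+\Gamma_n)V_n+f_n,\qquad f_n:=\tfrac12e^{2L}\big(b_n(y)DX_n+b_n(-y)D\ti X_n\big),
\]
where $\Gamma_n$ is the mean of $G'$ over the segment from $\ti X_n$ to $X_n$.
Suppose that $|V_n|\le Ke^y$ on $[0,y_1]$. Then $|X_n|\le Ce^{-y}+2Ke^{y-2L}$ there, and
\[
\int_0^{y_1}\big(|\Gamma_n|+e^{-y}|f_n|\big)\,dy\le C+o(1)
\]
with $C$ independent of $K$. By \eqref{gron}, $|V_n|\le C'e^y$ with $C'$ independent of $K$. Taking $K=2C'$, we obtain this bound on $[0,L]$. Consequently $|X_n|\le Ce^{-y}$ and $\dot V_n=\cA V_n+O(e^{-y})$, and $V_n\to W$ locally uniformly. It follows that $e^{-\mu L}\xi_{V_n}(L)\to B(W)$, and that the $\eta$ and $k$ components of $V_n$ are bounded. The conclusion now follows from $e^LX_n(L)=e^L\cR X_n(-L)+2e^{-L}V_n(L)$.
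\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_glue}]
We use the notation of Definition \ref{def_adm}. Define $\Psi:\R^5\to\C^2\times\R$ by
\[
\Psi(s_1,s_2,\nu,\ell,k):=\big(2\nu e^{2i\ell}(s_1v_1+g_1)-\zeta_1\zeta_2,\ 2\nu e^{2i\ell}(s_2v_2-g_2)-\zeta_1\zeta_2,\ k\big).
\]
By admissibility, the equation $s_1v_1+g_1=s_2v_2-g_2$ has a unique real solution $(s_1,s_2)$, and the common value is not zero. Hence $\Psi$ has a zero with $\nu>0$, at which its differential is invertible. Let $\mathcal B$ be a small closed ball around this zero. Let $\mathcal D_j$ be a small closed disc around $\zeta_j$, on which $H$ is defined and has no other zero. Our parameters are
\[
(\zeta_1',\zeta_2',s_1,s_2,\nu,\ell,k)\in\mathcal K:=\mathcal D_1\times\mathcal D_2\times\mathcal B .
\]

For a large integer $n$, put $L:=\pi n+\ell$ and $\tau_1:=e^{2L}/\nu$. We shall place the two waves at $\tau_1$ and $\tau_1+2L$. Proposition \ref{prop_far}, applied at $\tau_0=\tau_1-L$ and at $\tau_0=\tau_1+3L$, gives solutions $F^\pm$ with
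\begin{align*}
e^LX^-(\tau_1-L)&=[\zeta_1'e^{-iL},0,0]+o(1),\\
e^LX^+(\tau_1+3L)&=[0,\zeta_2'e^{-iL},k]+o(1).
\end{align*}
We continue them as solutions of \eqref{prof} and put
\[
X^{(1)}(y):=X^-(\tau_1+y),\qquad X^{(2)}(y):=\cR X^+(\tau_1+2L-y).
\]
These solve \eqref{sys} with $b=1/(\tau_1+y)$ and $b=-1/(\tau_1+2L-y)$. So Lemma \ref{lem_pass} applies to them with $\nu$ and $-\nu$, respectively. As $\mathcal K$ is compact, its conclusions hold uniformly in the parameters. Put
\[
W_1:=\nu(s_1Z_1+Y_1),\qquad W_2:=\nu(s_2Z_2-Y_2).
\]

Let $H_{n,j}$ be the value of $\xi-\eta$ at $X^{(j)}(0)-e^{-2L}W_j(0)$. By Lemma \ref{lem_pass} (i), $H_{n,j}$ is continuous on $\mathcal K$ and converges uniformly to $H(\zeta_j')$. On the closed set $\mathcal Z_n:=\{H_{n,1}=H_{n,2}=0\}$ we therefore have $\zeta_j'\to\zeta_j$ uniformly. On this set we also have
\[
X^{(j)}(0)-\cR X^{(j)}(0)=2e^{-2L}W_j(0).
\]
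By Lemma \ref{lem_pass} (ii), both $X^-$ and $X^+$ then reach $\tau_1+L$, and
\begin{align*}
&e^L(X^--X^+)(\tau_1+L)\\
&\quad=\big[2B(W_1)e^{iL}-\zeta_2e^{-iL},\ \zeta_1e^{-iL}-2B(W_2)e^{iL},\ -k\big]+o(1).
\end{align*}
Multiply the three components of the left-hand side by $\zeta_1e^{iL}$, $-\zeta_2e^{iL}$ and $-1$. We obtain a continuous map $\Psi_n$ on $\mathcal Z_n$ with $\sup_{\mathcal Z_n}|\Psi_n-\Psi|\to0$. By Tietze's theorem, $\Psi_n$ has a continuous extension to $\mathcal K$ with $\sup_{\mathcal K}|\Psi_n-\Psi|\to0$.

Thus $(H_{n,1},H_{n,2},\Psi_n)$ converges uniformly on $\mathcal K$ to the product map $H\times H\times\Psi$. The latter has no zero on $\p\mathcal K$ and has nonzero Brouwer degree. Hence $(H_{n,1},H_{n,2},\Psi_n)$ has a zero for large $n$. This zero lies in $\mathcal Z_n$, so $X^-(\tau_1+L)=X^+(\tau_1+L)$. Therefore $F^-$ and $F^+$ are parts of one profile $F_n$.

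On $[\tau_1-L,\tau_1+3L]$ we have $h/h(\tau_1)\to1$ uniformly, and the energy density is $h^3(\frac12X_1^2-\sigma X_0^4)\,d\tau$. Moreover, $|X^{(j)}|\le Ce^{-|y|}$ and $X^{(j)}\to\Phi_j$ locally uniformly. Outside this interval, $\int F_n^4=O(1)$ by Proposition \ref{prop_far}. We conclude that
\[
E_2(F_n)\ge h(\tau_1)^3\big(E_2(\Phi_1)+E_2(\Phi_2)+o(1)\big)-O(1)\to\infty.\qedhere
\]
\end{proof}

\section{even waves near the integrable equation}

Put $c_*:=(0,0,5,1)$. In this section we verify the criterion of Section 4 near $c_*$.

\begin{prop}\label{prop_pair}
For every $c$ sufficiently close to $c_*$ with $pq\ne0$, there is an admissible pair of even waves, both with positive energy $E_2$.
\end{prop}

For $\theta\in\R$, define
\[
Q_\theta(y):=2\p_y\arctan\frac{\sin(y+\theta)}{\cosh y}.
\]
Then $\sqrt2Q_\theta$ is the modified KdV breather whose two frequency parameters equal $1$. We use the following facts from Alejo and Mu\~noz \cite[Sections 1--3]{AM}. The function $Q_{\theta-4t}(x+2t)$ solves $\p_tu+\p_x^3u+6u^2\p_xu=0$, and
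\begin{align}
&Q_\theta^{(4)}+10Q_\theta^2Q_\theta''+10Q_\theta(Q_\theta')^2+6Q_\theta^5+4Q_\theta=0,\label{br1}\\
&\int_\R Q_\theta^2=4,\qquad\frac12\int_\R\big((Q_\theta')^2-Q_\theta^4\big)=\frac43 .\label{br2}
\end{align}
By \eqref{br1}, the jet $X^\theta$ of $Q_\theta$ solves the autonomous system for $c=c_*$, for which $\sigma=1/2$. The explicit formula shows that, with $\zeta_*:=4-4i$,
\begin{equation}\label{br3}
X^\theta=\Phi_{\zeta_*e^{i\theta}},\qquad X^\theta(y)=\cR X^{-\theta}(-y).
\end{equation}
We introduce the odd real analytic functions
\[
M_0(\theta):=\int_\R(Q_\theta')^3,\quad M_1(\theta):=\int_\R Q_\theta(Q_\theta')^3,\quad M_2(\theta):=\int_\R Q_\theta^3(Q_\theta')^3 .
\]
The proof of Proposition \ref{prop_pair} rests on two lemmas.

\begin{lem}\label{lem_ind}
The functions $M_0,M_1,M_2$ are linearly independent.
\end{lem}

\begin{proof}
Put $S_m(\theta):=\int_\R Q_\theta^m$. The modified KdV equation gives
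\[
8S_m'=m(m-1)(m-2)\int_\R Q_\theta^{m-3}(Q_\theta')^3.
\]
So it suffices to show that $1,S_3,S_4,S_6$ are linearly independent. For $|\Re t|<\pi/2$, put
\[
\ti Q_t(x):=-i\p_x\log\frac{\cosh(x+it)+i\sin x}{\cosh(x+it)-i\sin x}.
\]
For real $x$, the numerator and the denominator have positive real part. Moreover, $\ti Q_{i\theta}(x)=Q_\theta(x-\theta)$. Hence $\int_\R\ti Q_t^m\,dx$ is a holomorphic continuation of $S_m$ to this strip.

Let $t=\pi/2-\e$ and $\e\downarrow0$. Then
\[
\ti Q_t=i\p_x\log(D_-/D_+),\qquad D_\pm:=\sinh(x-i\e)\pm\sin x .
\]
For $\e=0$, the only real zero of $D_\pm$ is $x=0$, which is simple for $D_+$ and triple for $D_-$. For small $\e>0$, these zeros move to $x\approx i\e/2$ and to the three points with $x^3\approx3i\e$. Exactly one of the four lies in the lower half-plane, near $x_\e:=-i(3\e)^{1/3}$. We replace a fixed small interval around $0$ by the lower half-circle. The integral over the new contour is bounded as $\e\to0$, and we pick up the residue at this zero.

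Put $x=x_\e w$. Then $D_-/(i\e)\to w^3-1$ and $D_+/(2x_\e)\to w$ locally uniformly. Hence $x_\e\ti Q_t(x_\e w)\to iR(w)$ on a small circle around $w=1$, where
\[
R(w):=\p_w\log\frac{w^3-1}{w},\qquad R(1+s)=\frac1s+\frac23s-s^2+\frac{10}9s^3-\frac{10}9s^4+\cdots .
\]
The residues of $R^3$, $R^4$ and $R^6$ at $w=1$ are $2$, $-4$ and $-80/3$, none of which is zero. Therefore
\[
\Big|\int_\R\ti Q_t^m\,dx\Big|\sim\e^{-(m-1)/3}\qquad(m=3,4,6).
\]
These are three different rates of growth, and the lemma follows.
\end{proof}

\begin{lem}\label{lem_two}
Let $c_n\to c_*$ with $p_nq_n\ne0$. After passing to a subsequence, there are arbitrarily small numbers $\bar\theta>0$ with the following property. For large $n$, the system with coefficients $c_n$ has a regular even wave $\Phi$ and odd solutions $Z,Y$ as in Definition \ref{def_adm} such that, as $n\to\infty$,
\begin{align*}
&\Re v=\frac{p_n}8\big(M_1'(\bar\theta)+o(1)\big),\qquad\Im v=\frac{q_n}{16}\big(M_2'(\bar\theta)+o(1)\big),\\
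&g\to\tfrac45(1+i),\qquad E_2(\Phi)\to\tfrac83 .
\end{align*}
\end{lem}

\begin{proof}
Put $\e_n:=|p_n|+|q_n|+\al_n^2$ and $\ell_n:=\frac12\log(1/\e_n)$. We may assume that
\[
\e_n^{-1}(p_n,q_n,\al_n^2)\to(\bar p,\bar q,\bar a)\ne0,\qquad e^{2i\ell_n}\to e^{i\vartheta}.
\]
Define
\[
\Xi:=\frac{\bar a}{64}M_0^2+\frac{\bar p}8M_1+\frac{i\bar q}{16}M_2 .
\]
Since $M_0^2$ is even and $M_1,M_2$ are odd, Lemma \ref{lem_ind} shows that $\Xi\not\equiv0$. Also $\Xi(0)=0$.
Let $X_n(y;\theta)=[\xi_n,\eta_n,k_n]$ be the solution $\Phi_{\zeta_*e^{i\theta}}$ for the coefficients $c_n$. For each $y_0$, we have $e^{-y}|X_n-X^\theta|\to0$ uniformly in $y\le y_0$ and in $\theta$.

\emph{Step 1: the solution after the first breather.} Fix $K\ge1$. We claim that for large $n$
\begin{equation}\label{tail}
|X_n(y;\theta)|\le C_Ke^{-|y|}\qquad(y\le\ell_n+K).
\end{equation}
Let $\Lambda$ be large, and let $y_0$ be large in terms of $\Lambda$. On $(-\infty,y_0]$ the claim holds for large $n$ with an absolute constant. By \eqref{br3}, $e^{\mu y_0}\eta_n(y_0)$ is close to $\zeta_*e^{-i\theta}$. Suppose that $|X_n|\le\Lambda e^{-y}$ on $[y_0,y_1]$ with $y_1\le\ell_n+K$. Then
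\[
\frac d{dy}(e^{\mu y}\eta_n)=O(\Lambda^3e^{-2y}),
\]
so $|\eta_n|\sim e^{-y}$ on this interval. Integrating the identities of Lemma \ref{lem_flux} (ii) from $-\infty$ gives $|\kappa(X_n)|\le C\e_n^{1/2}$ and $|J(X_n)|\le C\e_n$. Since $\e_n^{1/2}\le e^{K-y}$, we obtain $|k_n|\le C_Ke^{-y}$ and then $|\xi_n\eta_n|\le C_Ke^{-2y}$. All these constants are independent of $\Lambda$. Hence $|X_n|\le C_Ke^{-y}$ on $[y_0,y_1]$, and \eqref{tail} follows by continuity if $\Lambda>C_K$.

Let $y=\ell_n+r$ with $|r|\le K$. By \eqref{tail} and dominated convergence, the same identities give, uniformly in $\theta$ and $r$,
\begin{align*}
&e^{\mu y}\eta_n\to\zeta_*e^{-i\theta},\qquad 4k_n=-\al_n\big(M_0(\theta)+o(1)\big)+O(\e_n^{3/2}),\\
&\xi_n\eta_n=J(X_n)+\tfrac14k_n^2+O(\e_n^2)=\e_n\big(\Xi(\theta)+o(1)\big).
\end{align*}
Consequently
\begin{equation}\label{ratio}
\xi_n/\eta_n\to\zeta_*^{-2}\,\Xi(\theta)\,e^{i\vartheta+2i\theta+2\mu r}.
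\end{equation}

\emph{Step 2: the even waves.} For small $\theta>0$ we have $\Xi(\theta)\ne0$. The right-hand side of \eqref{ratio} has modulus one exactly when $2r=\log(32/|\Xi(\theta)|)$. Its argument is then
\[
\Theta(\theta)=\arg\Xi(\theta)-\log|\Xi(\theta)|+2\theta+\text{const}.
\]
If $d\ge1$ is the order of the zero of $\Xi$ at $0$, then $\Theta'=-d/\theta+O(1)$. So there are arbitrarily small $\bar\theta>0$ with $\Theta(\bar\theta)\in2\pi\Z$ and $\Theta'(\bar\theta)<0$.

Fix such a $\bar\theta$ and the corresponding $\bar r$, and take $K>|\bar r|$. Near $(\bar\theta,\bar r)$ we have $|\xi_n|\sim|\eta_n|\sim\e_n^{1/2}$, and the equation gives $\p_r\log|\xi_n/\eta_n|=2+o(1)$. Thus the set $|\xi_n|=|\eta_n|$ is a real analytic graph over an interval of $\theta$. Along this graph, a branch of $\arg(\xi_n/\eta_n)$ is analytic and converges uniformly to $\Theta(\theta)-\Theta(\bar\theta)$. It therefore has an isolated zero $\theta_n\to\bar\theta$ at which it changes sign. The corresponding point $(\theta_n,L_n)$, where $L_n=\ell_n+\bar r+o(1)$, is an isolated zero of $\xi_n-\eta_n$ with index $\pm1$.
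Now $(\xi_n-\eta_n)(y;\theta)=H(\zeta_*e^{i\theta+\mu y})$, and $(\theta,y)\mapsto\zeta_*e^{i\theta+\mu y}$ is a local diffeomorphism. Hence $\Phi:=X_n(\cdot+L_n;\theta_n)$ is a regular even wave. By \eqref{tail}, \eqref{br2} and evenness, $E_2(\Phi)\to8/3$.

\emph{Step 3: the numbers $v$ and $g$.} We write $X_n$ for $X_n(\cdot;\theta_n)$ and keep the variable $y$, so that the center of $\Phi$ is at $L_n$. Put $\om:=-i\zeta_*e^{-i\bar\theta}$. Let $Z_n$ be the odd solution with $\nu=0$ and
\[
Z_n(L_n)=e^{-\mu L_n}[-\om,\om,0],
\]
where the scalar factor multiplies the first two components. By \eqref{gron} and \eqref{tail}, $|Z_n(y)|\le Ce^{-y}$ for $y\le L_n$. Apply Duhamel's formula from $L_n$. By dominated convergence, every locally uniform limit of a subsequence of $Z_n$ is $O(e^{-y})$ and solves
\[
Z(y)=[0,\om e^{-\mu y},0]-\int_y^\infty e^{(y-s)\cA}G'(X^{\bar\theta})Z\,ds .
\]
This equation has only one such solution. By \eqref{unst} and \eqref{br3}, it is $\p_\theta X^\theta|_{\theta=\bar\theta}$. Thus $Z_n$ converges to this function. Since $|X_n|^3|Z_n|\le Ce^{-2|y|}$, Lemma \ref{lem_B} and dominated convergence give the formulas for $v$.

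Let $Y_n$ be the odd solution with $\nu=1$ and $Y_n(L_n)=0$. By \eqref{gron} and \eqref{tail},
\[
|Y_n(y)|\le C\int_y^{L_n}e^{s-y}|X_n(s)|\,ds\le CL_ne^{-y}\qquad(y\le L_n).
\]
Hence $\int_{-\infty}^{L_n}d\fm(X_n)Y_n\,dy=O(\e_nL_n)\to0$. By Lemma \ref{lem_B}, Lemma \ref{lem_flux} (iii) and \eqref{br2},
\[
g\to\int_\R dJ(X^{\bar\theta})DX^{\bar\theta}\,dy=\tfrac15(4+4i).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_pair}]
Suppose that the assertion fails along a sequence $c_n\to c_*$ with $p_nq_n\ne0$. The functions $M_1'$ and $M_2'$ are analytic and linearly independent, by Lemma \ref{lem_ind} and oddness. So on some interval $(0,\theta_0)$ neither of them vanishes and $M_2'/M_1'$ is strictly monotone. Apply Lemma \ref{lem_two} with two different values $\bar\theta_1,\bar\theta_2$ in this interval. The slopes of $v_1$ and $v_2$ are
\[
\frac{\Im v_j}{\Re v_j}=\frac{q_n}{2p_n}\Big(\frac{M_2'(\bar\theta_j)}{M_1'(\bar\theta_j)}+o(1)\Big).
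\]
Their quotient has a limit different from $1$, while the slopes of $g_1$ and $g_2$ both tend to $1$. Hence, for large $n$, the numbers $v_1,v_2$ are independent, and $g_j\in\R v_j$ cannot hold for both $j$. Both energies are positive, and we have a contradiction.
\end{proof}

\section{main estimates}

We return to the partial differential equation, with arbitrary $c$ and $\M=\T$ or $\R$. Let $u_a\in C^1([-T,0):H^\infty(\M))$ satisfy
\begin{equation}\label{ua}
\|\p_x^ju_a(t)\|_{L^\infty}\le C_j\la(t)^{j+1}\qquad(j\ge0),
\end{equation}
and put $r:=\p_tu_a+\p_x^5u_a+N(u_a)$. Constants in this section may depend on $c$, on the $C_j$ and on an upper bound for $T$.

\begin{prop}\label{prop_back}
Assume that $\int_{-T}^0|s|^{-K}\|r(s)\|_{H^m}\,ds<\infty$ for all $K$ and $m$. There are $K_0,\e_0>0$ such that, if this integral is at most $\e_0$ for $(K,m)=(K_0,7)$, then \eqref{eq} has a solution $u=u_a+w\in C([-T,0):H^\infty)$ with
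\begin{equation}\label{west}
\|w(t)\|_{H^m}\le C\int_t^0|s|^{-C}\|r(s)\|_{H^m}\,ds\qquad(m\ge7).
\end{equation}
Here $C$ depends also on $m$ and on a bound for $\sup_t\|w(t)\|_{H^{m-1}}$. In particular, $\|w(t)\|_{H^m}=O(|t|^K)$ for all $K$ and $m$.
\end{prop}

The proposition follows from an energy estimate for the regularized equation
\begin{equation}\label{weq}
\p_tw+\p_x^5w+N(u_a+w)-N(u_a)=-r+\e\p_x^4w\qquad(0\le\e\le1).
\end{equation}

\begin{lem}\label{lem_en}
Let $m\ge7$ and $[t_0,t_1]\subset[-T,0)$. Let $w\in C^1([t_0,t_1]:H^\infty)$ solve \eqref{weq} with $\|w(t)\|_{H^{m-1}}\le B$. Then, with $C=C(m,B)$ independent of $\e,t_0,t_1$,
\[
\|w(t)\|_{H^m}\le C|t_1|^{-C}\|w(t_1)\|_{H^m}+C\int_t^{t_1}|s|^{-C}\|r(s)\|_{H^m}\,ds .
\]
\end{lem}

\begin{proof}
Put $u:=u_a+w$, $w_j:=\p_x^jw$ and
\[
\|w\|_*^2:=\sum_{j=0}^m\la^{2(m-j)}\|w_j\|_{L^2}^2 .
\]
By \eqref{ua} and Sobolev's inequality, $|\p_x^ju|\le C\la^{j+1}$ for $j\le m-2$. Since $\p_tu=-\p_x^5u-N(u)+\e w_4$, we also have $|\p_tu|\le C\la^6$. For $j=m-1$ and $j=m$, Leibniz's rule gives
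\[
\p_tw_j+w_{j+5}+2\ga u^2w_{j+3}+d_j\p_x(u^2)w_{j+2}+a_jw_{j+1}=f_j-\p_x^jr+\e w_{j+4},
\]
where $d_j:=\be+4\ga+2\ga j$ and $a_j$ is a polynomial in $u,\p_xu,\p_x^2u$ of weight $4$. Each monomial of $f_j$ has weight $j+6$ and contains a factor $w_i$, and all its factors $w_i$ have $i\le j$. We estimate the one of highest order in $L^2$. The other factors $w_i$ have $i\le(j+3)/2\le m-2$. Therefore $\|f_j\|_{L^2}\le C\la^{5+j-m}\|w\|_*$.

Let $\mathcal O$ denote any quantity bounded by $C\la^5\|w\|_*^2+C\la^m\|r\|_{H^m}\|w\|_*$. Integration by parts, in which $u$ receives at most five derivatives, yields
\begin{align*}
\frac d{dt}\int w_m^2&=(2d_m-6\ga)\int\p_x(u^2)w_{m+1}^2+2\e\int w_{m+2}^2+\mathcal O,\\
\frac d{dt}\int u^2w_{m-1}^2&=5\int\p_x(u^2)w_{m+1}^2-2\e\int\p_x(u^2w_{m-1})w_{m+2}+\mathcal O,\\
\frac d{dt}\Big(\la^{2m}\int w^2\Big)&=\mathcal O .
\end{align*}
In the last line we used $\p_t\la=\la^6$. Define
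\[
\cE:=\int w_m^2-\frac{2d_m-6\ga}5\int u^2w_{m-1}^2+K\la^{2m}\int w^2 .
\]
By interpolation, $\cE\sim\|w\|_*^2$ if $K$ is large. The terms containing $w_{m+1}^2$ cancel in $d\cE/dt$. As $\|\p_x(u^2w_{m-1})\|_{L^2}\le C\la^2\|w\|_*$, the sum of the two terms containing $\e$ is at least $-C\la^4\cE$. Since $\la^5=1/(5|t|)$, we obtain
\[
-\frac{d\cE}{dt}\le\frac C{|t|}\cE+C\la^m\|r\|_{H^m}\cE^{1/2}.
\]
Gronwall's inequality, applied backward from $t_1$, completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_back}]
Let $w^{(n)}$ solve \eqref{weq} backward in time, with $\e=1/n$ and $w^{(n)}(-1/n)=0$. In this direction \eqref{weq} is a semilinear parabolic equation of order four whose nonlinearity has order three. So a smooth solution exists as long as its $H^7$ norm stays bounded (cf.\ \cite[Section 2]{T}).
Lemma \ref{lem_en} with $m=7$ and $B=1$ determines $K_0$ and $\e_0$ such that $\|w^{(n)}\|_{H^7}\le1$ on $[-T,-1/n]$, by continuity. Induction on $m$ then gives \eqref{west} for $w^{(n)}$, uniformly in $n$. The equation bounds the time derivatives on compact subintervals. A subsequence therefore converges locally uniformly, together with all its $x$ derivatives. The limit solves \eqref{weq} with $\e=0$ and satisfies \eqref{west}.
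\end{proof}

\begin{rem}\label{rem_stab}
After a translation in time, Lemma \ref{lem_en} applies with $r=0$ when $u_a$ is a solution in $C([t_0,t_1]:H^\infty)$. It shows that such solutions are unique. By the argument above, all final data close to $u_a(t_1)$ in $H^\infty$ produce solutions on $[t_0,t_1]$ which are close to $u_a$. Local existence in $H^\infty$ follows in the same way. The symmetry $(t,x)\mapsto(-t,-x)$ gives the corresponding statements forward in time.
\end{rem}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

If $u$ solves \eqref{eq}, then $u/\varrho$ solves it with coefficients $(\varrho^2\al,\varrho^2\be,\varrho^2\ga,\varrho^4\de)$. This change preserves $A_1$ and $A_2$, and it multiplies $E_1$ and $E_2$ by $\varrho^{-2}$. Let $\mathcal U$ be the union over $\varrho>0$ of the images of an open neighborhood of $c_*$ in which Proposition \ref{prop_pair} holds.

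\begin{proof}[Proof of Theorem \ref{thm2}]
The profiles are given by Propositions \ref{prop_pair} and \ref{prop_glue}. Fix one of them and put $U(t,x):=\la F(\la x)$. By \eqref{decay},
\[
|\p_x^jU|\le C_j\min\{\la,|x|^{-1}\}^{j+1}.
\]
Since $U$ solves \eqref{eq}, all its derivatives in $t$ and $x$ are bounded away from $x=0$. Hence $U$ extends smoothly to $\{t\le0,\ x\ne0\}$.

On $x\ne0$, equation \eqref{eq} has a unique formal solution $\sum_jt^jv_j(x)$ with $v_0=\chi U(0,\cdot)$. Each $v_j$ is a differential polynomial in $v_0$ without constant term. Thus
\[
v_j-\frac1{j!}\p_t^j(\chi U)(0,\cdot)
\]
vanishes outside the support of $\chi$ and on the interior of $\{\chi=1\}$. By Borel's lemma, there is a smooth function $V(t,x)$ which vanishes on the same sets and has these Taylor coefficients at $t=0$. Put
\[
u_a(t,x):=\sum_{j=1}^l(\chi U+V)(t,x-x_j).
\]
The summands have disjoint supports, and \eqref{ua} holds. The error $r$ is compactly supported in $x$ and vanishes near each $x_j$. It is smooth up to $t=0$ and vanishes there to infinite order. Hence Proposition \ref{prop_back} applies for small $T$. It gives a solution $u=u_a+w$ with $\|w\|_{H^m}=O(|t|^K)$ for all $K$ and $m$. Since $U$ and its derivatives are $O(|x|^{-1})$ away from $x=0$, uniformly in $t$, we obtain \eqref{rates}.
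\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
If (i) holds, then (ii) follows from Theorem \ref{thm2} by a translation in time, because $E_1(F)$ and $E_2(F)$ are positive. If (i) fails, then $E_1$ or $E_2$ is conserved by Lemma \ref{lem_flux} (i), and (ii) is impossible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\vp\in H^\infty(\R)$, $m\ge7$ and $\e>0$. It suffices to find a datum which blows up and lies within $3\e$ of $\vp$ in $H^m$. We may assume that the solution with datum $\vp$ is global.

Let $u_1$ be a solution on $[-T,0)\times\R$ constructed above with $l=1$. Replacing it by $\varrho u_1(\varrho^5t,\varrho x)$ with small $\varrho$, which enlarges $T$, we may assume that $\|u_1(-T)\|_{H^m}<\e$. By Remark \ref{rem_stab}, there is a solution $u_2\in C([-T,0]:H^\infty)$ such that $u_2(0)$ has compact support and $\|u_2(-T)-\vp\|_{H^m}<\e$.

Outside a fixed compact set, both $u_1$ and $u_2$ are $O(|t|^K)$ in $H^j$ for all $K$ and $j$. For $u_1$ this holds by construction. For $u_2$ it follows from Taylor's formula, since all $\p_t^ju_2(0)$ are supported in the support of $u_2(0)$. By dominated convergence,
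\[
\int_{-T}^0|t|^{-K}\|u_i(t)\|_{H^j(|x|>R/2)}\,dt\to0\qquad(R\to\infty,\ i=1,2).
\]
The function $u_a:=u_1(t,x-R)+u_2(t,x)$ satisfies \eqref{ua} uniformly in $R$. Every monomial of its error $r$, and of the derivatives of $r$, contains a factor from each summand. We estimate a factor from the first summand in $L^2$ on $x<R/2$, and one from the second on $x>R/2$. The other factors are bounded by powers of $\la$. Hence $\int_{-T}^0|t|^{-K}\|r\|_{H^j}\,dt\to0$ for all $K$ and $j$.

For large $R$, Proposition \ref{prop_back} and induction on the order in \eqref{west} give a solution $u=u_a+w$ on $[-T,0)$ with $\sup_t\|w(t)\|_{H^m}<\e$. Then $\|u(-T)-\vp\|_{H^m}<3\e$, and $\|u(t)\|_{L^2}\to\infty$ as $t\uparrow0$.
\end{proof}

\end{document}
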